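\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\b#1{{\boldsymbol{#1}}}
\def\dpar{\partial}
\def\dbar{\bar\partial}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\eps{\varepsilon}
\def\Och{\Omega^{ch}}
\def\Mb{\overline{M}}
\def\sG{{\sf G}}
\def\sL{{\sf L}}
\def\sI{{\sf I}}
\def\pv{{\rm pv}\!\!}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Instanton Corrections and the Chiral de Rham Complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct instanton corrections of all degrees to the chiral de Rham complex of any flag variety $G/P$, by integration over spaces of stable maps. The resulting vertex algebra has the quantum cohomology ring as its Lian--Zuckerman algebra. When $G$ has no factor of type $G_2$, $F_4$ or $E_8$, we prove that the instantons remove every state of positive conformal weight if and only if the quantum cohomology is semisimple.
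\end{abstract}
\maketitle

\section*{Introduction}

The cohomology ring of a projective manifold $X$ has two well-known refinements which come from the sigma model. One is quantum cohomology, which takes account of the rational curves in $X$. The other is the cohomology $H^*(X,\Och)$ of the chiral de Rham complex of Malikov, Schechtman and Vaintrob~\cite{msv}, a vertex algebra which has $H^*(X)$ as its part of conformal weight zero. According to Kapustin and Witten~\cite{kap,witten} this vertex algebra is only the perturbative approximation to the half-twisted sigma model. In the full theory the rational curves should correct both the operator products and the differential.

Homotopy algebra alone does not see these corrections. Lian and Zuckerman~\cite{lz} found a Gerstenhaber structure on the BRST cohomology of a topological vertex algebra. G\'alvez, Gorbounov and Tonks~\cite{ggt} lifted it to a $G_\infty$ structure when the weights are non-negative, with the chiral de Rham complex as their main example. Their argument rests on the fact that the positive weights are BRST acyclic, and the product it lifts is the classical one. The question with which they began, of what structure the higher weights carry, thus has a geometric counterpart: what do the rational curves do to them?

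In this paper we answer this for the flag varieties $X=G/P$. Theorem~\ref{main} gives a sequence of operations on the Dolbeault complex of $\Och$, defined by principal value integrals over spaces of stable maps, which satisfy the vertex algebra axioms up to coherent homotopy. The cohomology is a family of vertex algebras $V_q$ with
$$V_{q=0}=H^*(X,\Och),\qquad\qquad H^*_{\rm BRST}(V_q)=QH_q(X),$$
where $QH_q(X)$ is the small quantum cohomology at the parameter $q$; see Theorem~\ref{vertex}. In Theorem~\ref{gap} we show, for invertible $q$, that
$$V_q\text{ vanishes in all positive weights}\iff QH_q(X)\text{ is semisimple}.$$
For a Grassmannian, for example, the infinitely many perturbative states of positive weight cancel in pairs, as is expected of a theory with a mass gap. For the symplectic Grassmannians $IG(2,2m)$, $m\geq3$, some of them survive.

The closest earlier work is that of Malikov and Schechtman~\cite{ms-toric}. Starting from Borisov's lattice vertex algebras~\cite{borisov}, they obtained the quantum cohomology of toric varieties by an algebraic deformation, and proved that for projective space the deformed algebra collapses to weight zero~\cite[Theorem 2.5A]{ms-toric}. They also asked for conformal vertex algebras whose weight zero part is the quantum cohomology of a given $X$~\cite[2.5.1]{ms-toric}. Their method, like that of Frenkel and Losev~\cite{fl}, depends on the toric structure. For the related $(0,2)$ models there are physical arguments of Tan and Yagi~\cite{ty} for complete flag manifolds, and a theorem of Arakawa and Malikov~\cite{am} for $\mathbb P^1$.

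Our construction combines three known ideas. Kapranov and Vasserot~\cite{kv} showed that sections of $\Och$ are distributions on the formal loop space. Frenkel, Losev and Nekrasov~\cite{fln} proposed to integrate observables of higher weight over spaces of holomorphic maps, regularising the divergences at the boundary. The passage from boundary strata to homotopy algebras is familiar from~\cite{ksv}.

We should point out two limitations. Homogeneity is used to make the moduli spaces smooth, and we do not treat targets such as Calabi--Yau manifolds, which would need virtual methods. Also, the implication from semisimplicity to vanishing is proved only when $G$ has no factor of type $G_2$, $F_4$ or $E_8$. Everything else holds for all $G/P$.

The paper is organised as follows. We first recall the chiral de Rham complex in the form we need. We then define its correlation functions on families of nodal curves and prove a sewing formula. In the third section we integrate them to obtain the homotopy structure, and in the fourth we pass to cohomology. We end with the application to semisimplicity.

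\section{The chiral de Rham complex}

Throughout, $X=G/P$ is a flag variety of dimension $n$, with $G$ complex semisimple. We write $c_1(\beta)$ for the degree of $TX$ on a curve class $\beta$. Since $TX$ is globally generated, every map $f$ to $X$ from a nodal curve $C$ of genus zero satisfies
\begin{equation}\label{convex}
H^1(C,f^*TX)=0,
\end{equation}
and $c_1(f_*[C])\geq2$ if $f$ is not constant.

Let $x=(x^1,\dots,x^n)$ be holomorphic coordinates on an open set, let $\psi=dx$, and write $\b x=(x,\psi)$. Consider a formal loop $\b x(t)=\sum_{m\in\Z}\b x_mt^m$. Let $\delta$ be an even vector killed by $\b x_m$ for $m<0$ and by $\dpar/\dpar\b x_m$ for $m\geq0$. We think of it as the delta function of the loops without poles. A local section of $\Och$ is a finite sum of terms
\begin{equation}\label{state}
a\;=\;\alpha(x_0,\psi_0)\;A(\b x_1,\b x_2,\ldots)\;B\Bigl(\frac\dpar{\dpar\b x_{-1}},\frac\dpar{\dpar\b x_{-2}},\ldots\Bigr)\,\delta,
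\end{equation}
where $\alpha$ is a holomorphic form and $A$, $B$ are polynomials. For $m>0$ both $\b x_m$ and $\dpar/\dpar\b x_{-m}$ have {\em weight} $m$. The {\em fermionic degree} counts the $\psi$ minus the $\dpar/\dpar\psi$, and is bounded in each weight. The vertex operators are the normally ordered products of the fields $\b x(z)$ and $\sum_mz^{-m-1}\dpar/\dpar\b x_m$ and their derivatives, and the vacuum is $\b1=\delta$.

For a holomorphic vector field $v$, let $v_m$ be the coefficient of $t^m$ in the Taylor expansion of $v(x(t))$ about $x_0$. Put
$$Q=\sum_m\psi_m\frac\dpar{\dpar x_m},\qquad\qquad\iota_v=\sum_mv_m\frac\dpar{\dpar\psi_m}.$$
The sheaf $\Och$ is glued by integrating the action $v\mapsto[Q,\iota_v]$ of vector fields~\cite{msv}. The operator $Q$ is globally defined. There are global sections $\sG$ and $\sL=Q\sG$ of weight two, with $\sL$ a conformal vector, and each $\xi\in\mathfrak g$ gives a global section $\sI_\xi$ of weight one. We shall need the modes
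\begin{equation}\label{modes}
\sG_{(0)}=\sum_m(m+1)\,x_{m+1}\frac\dpar{\dpar\psi_m},\qquad
(\sI_\xi)_{(j)}=\sum_m\xi_{m-j}\frac\dpar{\dpar\psi_m}.
\end{equation}
In particular $(\sI_\xi)_{(0)}=\iota_\xi$. These operators $\iota_\xi$ anticommute, and they kill $\sG$ and all the $\sI_\eta$.

Allowing $\alpha$ in (\ref{state}) to be a smooth form of any type gives the Dolbeault resolution of $\Och$. We denote its global sections by
$${\mathcal A}=\bigoplus_{k\geq0}{\mathcal A}^k,$$
where $k$ is the weight, and call them {\em states}. The parity of a state is the sum of its fermionic and Dolbeault degrees. Each weight component of $\Och$ has a finite filtration whose quotients are vector bundles~\cite{msv}. Hence $H^*({\mathcal A}^k,\dbar)$ is finite dimensional, and it does not change if we allow $\alpha$ to be a current.

Fix a Cartan subalgebra $\mathfrak t\subset\mathfrak g$. We note the following chiral version of the localisation theorem of Carrell and Lieberman~\cite{cl}.

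\begin{lem}\label{local}
Let $s\in\mathfrak t$ be regular. Then $({\mathcal A}^k,\dbar+\iota_s)$ is acyclic for $k>0$. For $k=0$ its cohomology is the algebra of functions on the finite set of zeros of $s$.
\end{lem}
\begin{proof}
It is enough to compute the cohomology sheaves of $\iota_s$. Where $s\neq0$ we may take $s=\dpar/\dpar x^1$, and then $\iota_s=\dpar/\dpar\psi^1_0$ is acyclic. Near a zero we may take $s=\sum w_ix^i\dpar/\dpar x^i$ with all $w_i\ne0$. The anticommutator of $\iota_s$ with
$$\sum_{i,m}\frac m{w_i}\,\psi^i_m\frac\dpar{\dpar x^i_m}$$
is then the weight operator. In weight zero we have the Koszul complex of a simple zero.
\end{proof}

\section{Correlation functions}

Let $C\to S$ be a family of compact nodal curves of genus zero over a complex manifold. Suppose it has disjoint sections $p_1,\dots,p_r$ in the smooth locus, and a fibre coordinate $t_i$ centred at each $p_i$. By (\ref{convex}) the space $H$ of maps from the fibres to $X$ is smooth over $S$.

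We thicken $H$ to a formal space $\widehat H$ by allowing infinitesimal poles. A point of $\widehat H$ over a non-reduced base is a map $f$, defined away from the $p_i$, whose restriction to the reduced base extends across them. We require that, in coordinates $x$ near $f(p_i)$,
$$x\circ f=\sum_mx^{(i)}_mt_i^m$$
has finitely many negative terms. The polar coefficients $y=(x^{(i)}_{-m})_{m>0}$ are then nilpotent.

\begin{lem}
Locally $\widehat H$ has coordinates $(u,y)$ relative to $S$, where the $y$ are formal, $H=\{y=0\}$, and the $u$ restrict to relative coordinates on $H$.
\end{lem}
\begin{proof}
Consider the problem of extending $f$ over a small extension of its base, with prescribed polar parts. Extensions exist locally on the curve, and two of them differ by a regular section of $f^*TX$. By (\ref{convex}) there is a global extension, and the extensions form a torsor under $H^0(C,f^*TX)$, which is the relative tangent space of $H$.
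\end{proof}

We regard the holomorphic differentials relative to $S$ as odd coordinates, and write $\b u=(u,du)$, $\b y=(y,dy)$ and $\b x^{(i)}_m=(x^{(i)}_m,dx^{(i)}_m)$. This gives a formal supermanifold $\b H$ over $S$. Its relative Berezin measure does not depend on the coordinates, since the even and odd Jacobians cancel.

A {\em smooth form} on $\b H$ is locally a power series in $\b y$ and $du$ whose coefficients are smooth $(0,*)$-forms on $H$. Formal changes of coordinates act by Taylor expansion in the holomorphic variables only. Partitions of unity exist: lift one from $H$ and divide by the sum. We always take them to be independent of the odd coordinates.

\begin{defn}
Let $a=a_1\otimes\dots\otimes a_r$ be a tensor product of states. Write it as $\alpha AB\,\delta$, as in (\ref{state}), using the variables $\b x^{(i)}_m$ for the $i$th factor and pulling back the antiholomorphic variables by evaluation at $p_i$. The {\em correlator} of $a$ is the distribution on $\b H$ given by
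\begin{equation}\label{corr}
\int_{\b H}\omega\,a\,\varphi\;=\;\int_H\omega\;\Bigl[\pm B\Bigl(-\frac\dpar{\dpar\b y}\Bigr)(\alpha A\varphi)\Bigr]_{\b y=0}.
\end{equation}
Here $\omega$ is a holomorphic form of top degree on $S$, $\varphi$ is a smooth form with small compact support, and $\pm$ is the Koszul sign.
\end{defn}

\begin{lem}\label{ward}
\begin{enumerate}
\item The correlator does not depend on the coordinates $u$ or $x$, and it commutes with $\dbar$.
\item If $a_i$ has weight $k$, then replacing $t_i$ by $\lambda t_i$, for a unit $\lambda$ on $S$, multiplies the correlator by $\lambda^{-k}$.
\item Let $E$ be $Q$ or $\iota_\xi$, acting on $\b H$ as the relative differential or as contraction with $\xi$. Then
$\int\omega\,(Ea)\varphi+(-1)^{|a|}\int\omega\,a\,E\varphi=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $N$ bound the weights of the $a_i$. Then (\ref{corr}) may be computed on the finite dimensional formal supermanifold $\b H_N$ on which $\b x^{(i)}_{-m}=0$ for $m>N$. There it is the Berezin integral of the generalised function $\alpha AB\,\delta(\b y)$, so it does not depend on $u$. Part (2) follows because $\delta(\b y)$ is invariant under scaling. Compatibility with $\dbar$ is clear.

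Give $\b x^{(i)}_{-m}$ order $m$. The correlator annihilates the ideal $J$ generated by the monomials of order $>N$ in the polar coefficients at any one point. If $f(\b x)$ is a function, the coefficient of $t^{-m}$ in $f(\b x(t))$ lies in $J$ for $m>N$. So when the loops are moved by a vector field in the variables $\b x$, the motion of $\b H_N$ does not affect (\ref{corr}). We may therefore apply the chain rule on $\b H_N$.

For the vector fields $Q$ and $\iota_\xi$, which preserve the Berezin measure, this gives (3). For an infinitesimal change $v$ of the coordinates $x$, it shows that the correlator of a fixed expression $a$ changes by the correlator of $[Q,\iota_v]a$, together with the ordinary change of the antiholomorphic variables. This is the gluing rule for states. Any two coordinate systems near a point are joined by a path, and (1) follows.
\end{proof}

Constant maps give back the known structure on $\Och$. First take $\mathbb P^1$ with the points $0,\infty$ and the coordinates $z,1/z$. A point of $\widehat H$ near a constant map is a Laurent polynomial $\sum x_mz^m$ whose non-constant coefficients are nilpotent. Integrating the correlator defines a pairing
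$$\langle\ ,\ \rangle\colon{\mathcal A}^k\otimes{\mathcal A}^k\to\C.$$
In a chart it is the tensor product of integration of forms with a perfect pairing of the finite dimensional spaces of polynomials $AB$. It thus identifies the continuous dual of ${\mathcal A}^k$ with the states whose coefficients are currents; compare~\cite{ms-dual}.

Now add a third point $z_1$, with coordinate $z-z_1$. A map is a constant plus its three polar parts. The variables $\b x^{(1)}_m$, $m\geq0$, are the Taylor coefficients at $z_1$ of the part which is regular there, and $\dpar/\dpar\b x^{(1)}_{-m}$ varies the map by $(z-z_1)^{-m}$. This is Wick's rule for a normally ordered product, so the integral of the correlator is
\begin{equation}\label{wick}
\langle Y(a_1,z_1)a_2,\,b\rangle,
\end{equation}
where $Y$ is the vertex operator of $\Och$.

Finally, let $C'\to S'$ and $C''\to S''$ be two families, each with one extra marked point, with coordinates $t'$ and $t''$. The equation $t't''=\eps$ joins them into a family over $S'\times S''\times\{\eps\}$. Let $\delta_\Delta$ be the current of integration over the diagonal of $X\times X$, and define kernels $K_k$ of weight $(k,k)$ by
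$$\sum_k\eps^kK_k=\delta_\Delta\,\exp\Bigl(-\sum_{m>0}\eps^m\Bigl(\b x''_m\frac\dpar{\dpar\b x'_{-m}}+\b x'_m\frac\dpar{\dpar\b x''_{-m}}\Bigr)\Bigr)\,\delta'\delta''.$$

\begin{lem}\label{sew}
To every order in $\eps$, the space $\b H$ of the joined family embeds in $\b H'\times\b H''\times\{\eps\}$. The direct image of the correlator of $a'\otimes a''$ is the correlator of
$$\sum_k\eps^k\;a'\otimes K_k\otimes a''.$$
Moreover $K_k$ is the inverse of the pairing on ${\mathcal A}^k$.
\end{lem}
\begin{proof}
Let $\eps$ be nilpotent. Away from the node the joined curve is the disjoint union of the two punctured curves. A function near the node is uniquely of the form
$$x_0+\sum_{m>0}x'_m(t')^m+\sum_{m>0}x''_m(t'')^m.$$
A map on the joined curve is therefore a pair of maps, with poles allowed at the extra points, such that
$$x'_0=x''_0,\qquad x'_{-m}=\eps^mx''_m,\qquad x''_{-m}=\eps^mx'_m\qquad(m>0).$$
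Evaluation at a point is a submersion to $X$, so these equations are part of a coordinate system. Integration over the submanifold is integration against the delta function of the equations and their differentials. The Taylor expansion of this delta function is $\sum\eps^kK_k$.

For the last statement apply this to two constant spheres, each with two points. By Lemma~\ref{ward}(2) the joined sphere gives $\eps^k\langle a,b\rangle$ on states of weight $k$. Hence contracting $a\otimes K_k\otimes b$ with two copies of the pairing gives $\langle a,b\rangle$.
\end{proof}

\section{Main theorem}

We now integrate the correlators over spaces of stable maps. For $r\geq1$ let
$$Z_r=\{(z_1,\dots,z_r)\in\C^r:\ z_r=0,\ z_i\neq z_j\text{ for }i\ne j\}.$$
A point of $Z_r$ marks $\mathbb P^1$ at $z_1,\dots,z_r,\infty$, with coordinates $t_i=z-z_i$ and $t_\infty=1/z$. The quotient $[Z_r/\C^*]$ is the locus of smooth curves in the smooth stack $\mathfrak M$ of all nodal curves of genus zero with $r+1$ marked points.

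For $(r,\beta)\neq(1,0)$ let $\Mb=\Mb_{0,r+1}(X,\beta)$ be the space of stable maps. It is a compact orbifold of dimension $n+c_1(\beta)+r-2$, and the parameters $\eps$ which smooth the nodes define a boundary divisor with normal crossings~\cite{fp}. By (\ref{convex}) it is smooth over $\mathfrak M$. By $G$-equivariance each evaluation map is a submersion on every boundary stratum. The spaces $\b H$, taken over smooth charts of $\mathfrak M$, descend to a thickening $\b M$ of $\Mb$.

We recall the principal value of Herrera and Lieberman~\cite{hl}. A compactly supported smooth form divided by a monomial in the $\eps$ has a principal value integral, which is independent of coordinates and vanishes on holomorphic derivatives. In coordinates it is given by the tensor product of the one-variable distributions $\eps^{-m}$. It satisfies the residue formula
\begin{equation}\label{stokes}
\pv\int\dbar\Phi\;=\;-2\pi i\sum_\Sigma\pv\int_\Sigma{\rm Res}_\Sigma\,\Phi.
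\end{equation}
Here $\Phi$ has top holomorphic degree and $\Sigma$ runs over the branches $\eps=0$ of the divisor. The residue is the coefficient of $d\eps/\eps$ in the expansion of $\Phi$ in powers of $\eps$, with $\bar\eps=d\bar\eps=0$. The changes of variable in the previous section alter an integrand only by holomorphic derivatives, so its results hold for principal values as well.

Let $\omega$ be an algebraic form of top degree on $Z_r$, homogeneous of degree $\deg\omega$ under dilation. Let $a=a_1\otimes\dots\otimes a_r$ have total weight $k$, and let $b$ be a state of weight $k-\deg\omega$, placed at $\infty$. By Lemma~\ref{ward}(2) the product of $\omega$ with the correlator of $a\otimes b$ is $\C^*$-invariant. Contraction with the generator of $\C^*$ makes it an integrand on the open part of $\b M$.

This integrand has poles of finite order along the boundary. Indeed $\omega$ is rational on a chart of $\mathfrak M$. Also each $t_i$ is a monomial in the $\eps^{\pm1}$ times a coordinate which is regular on the family, namely the corresponding affine coordinate on the component containing $p_i$.

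\begin{defn}
The operation $\mu^\beta(\omega;a_1,\dots,a_r)$, of weight $k-\deg\omega$, is defined by
$$\langle\mu^\beta(\omega;a),\,b\rangle\;=\;2\pi i\;\pv\int_{\b M}\omega\,(a\otimes b).$$
To fix signs we read the right hand side as an integral over a circle bundle $N$ inside the $\C^*$-bundle of parametrised maps, oriented by putting the direction of dilation first. We write $d_\beta=\mu^\beta(1;-)$ when $r=1$.
\end{defn}

\begin{lem}\label{smooth}
The operation $\mu^\beta$ takes states to states. It lowers the fermionic degree by $c_1(\beta)$ and the Dolbeault degree by $c_1(\beta)+r-2$. The operators $d_\beta$ extend continuously to states whose coefficients are currents.
\end{lem}
\begin{proof}
Choose local coordinates on $\Mb$ which include the $\eps$ and the point $f(\infty)$. The integrand is a finite sum of derivatives of the coefficients of $b$ at $f(\infty)$, each multiplied by a smooth form divided by a monomial in the $\eps$. Integrate first along the fibres of $f(\infty)$, and then by parts on $X$. This exhibits $\mu^\beta(\omega;a)$ as a smooth state which depends continuously on $a$. For $r=1$ the same argument applies to the transpose, and so $d_\beta$ extends to currents.

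There are $n+c_1(\beta)$ odd coordinates $du$ and $\dim\Mb$ antiholomorphic differentials to be saturated, while the pairing requires $n$ of each. This gives the degrees.
\end{proof}

It follows that for each $r$ only finitely many $\beta$ contribute.

A general point of a boundary divisor is a curve with two components. Let $C''$ be the one containing $\infty$, and let $I\subseteq\{1,\dots,r\}$ label the points on the other component $C'$. The divisors with $I=\emptyset$ do not correspond to compositions of operations, and the following lemma disposes of them.

\begin{lem}\label{tail}
The integrand has no pole along a divisor with $I=\emptyset$.
\end{lem}
\begin{proof}
A chart of $\mathfrak M$ near such a curve has coordinates $(z_i,w,\eps)$, where $w$ is the position of the node on $C''$. The dilations and translations of $C'$ act through $\eps\,\dpar/\dpar\eps$ and $\eps\,\dpar/\dpar w$. Contracting $dw\,d\eps$ with these two vector fields gives $\pm\eps^2$. So $\omega$, as a section of the canonical bundle of $\mathfrak M$, has a double pole at $\eps=0$.

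Let $\beta'\neq0$ be the class of $C'$. At $\eps=0$, restriction of maps to $C''$ is smooth of relative dimension $c_1(\beta')$. Choose coordinates $(u',u'',y)$ such that, at $\eps=0$, the $(u'',y)$ are coordinates for the restricted map. All the marked points lie on $C''$, so $\dpar x^{(i)}_m/\dpar u'$ is divisible by $\eps$. Hence the odd variables $du'$ occur in the integrand only in the combinations $\eps\,du'$, and this remains true after differentiation in $\b y$. All of them are needed for a form of top degree, so the correlator is divisible by $\eps^{c_1(\beta')}$. Since $c_1(\beta')\geq2$, this cancels the pole.
\end{proof}

For $I\neq\emptyset$ let $i_0$ be its largest element, and put $z_i=z_{i_0}+z'_i$ for $i\in I$. Then $z'$ is a point of $Z_{|I|}$, and the variables $z_{i_0}$ and $z_j$, $j\notin I$, form a point $z''$ of $Z_{r-|I|+1}$. Expanding for small $z'$ gives a series of products of homogeneous forms,
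$$\omega=\sum_j\omega''_{I,j}(z'')\wedge\omega'_{I,j}(z').$$

Let $q=(q_1,\dots,q_\rho)$ be variables corresponding to the Schubert curves, which freely generate the monoid of effective classes. Put $\mu^0(1;a)=\dbar a$ for $r=1$, and
$$\mu=\sum_\beta q^\beta\mu^\beta,\qquad\qquad D_q=\mu(1;-)=\dbar+\sum_{\beta\neq0}q^\beta d_\beta.$$
We regard the $dz_i$ as odd, so that all the operations $\mu$ are odd.

\begin{thm}\label{main}
For a suitable overall choice of sign of the integrals, the operations satisfy
\begin{equation}\label{rel}
\sum_{\emptyset\neq I\subseteq\{1,\dots,r\}}\;\sum_j\;\pm\,\mu\bigl(\omega''_{I,j};\;\mu(\omega'_{I,j};a_I),\;a_{I^c}\bigr)=0
\end{equation}
for every $r\geq1$. Here the inner operation is inserted at $z_{i_0}$ and the signs are the Koszul signs. The operators $Q$ and $\iota_\xi$ are derivations of all the operations.
\end{thm}
\begin{proof}
The sums are finite, because there are no states of negative weight. The last statement is Lemma~\ref{ward}(3), summed over a partition of unity.

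For (\ref{rel}) we apply (\ref{stokes}) to the integrand $\omega\,(a\otimes b)$ in class $\beta$. The left hand side gives the terms of (\ref{rel}) in which one of the two operations is $\dbar$, paired with $b$. By Lemma~\ref{tail} the right hand side is a sum over the divisors with $I\neq\emptyset$. These are parametrised by the spaces
$$\Mb'\times_X\Mb''=\Mb_{0,|I|+1}(X,\beta')\times_X\Mb_{0,r-|I|+2}(X,\beta''),$$
with $\beta'+\beta''=\beta$ and both factors stable. They correspond exactly to the remaining terms of (\ref{rel}).

Near such a divisor the curve is obtained by joining $C'$ and $C''$ with $t'=1/z'$ and $t''=z-z_{i_0}$. These are the coordinates used to define the two operations. For $i\in I$ we have $z_i=z_{i_0}+\eps z_i'$ and $t_i=\eps t'_i$. Let $k_I$ be the total weight of $a_I$. By Lemmas~\ref{ward}(2) and~\ref{sew} the integrand has the expansion
$$\sum_{j,k}\eps^{\,k+\deg\omega'_{I,j}-k_I}\;\frac{d\eps}\eps\;\;\omega''_{I,j}\,\omega'_{I,j}\;(a_I\otimes K_k\otimes a_{I^c}\otimes b),$$
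where the two forms are contracted with the dilations of $C''$ and $C'$. This also holds along the boundaries of $\Mb'$ and $\Mb''$. For there $t'$ and $t''$ differ from regular coordinates by monomials in the other smoothing parameters, and such a change only rescales $\eps$.

The residue selects $k=k_I-\deg\omega'_{I,j}$, which is the weight of the inner operation. Evaluation at the node is a submersion on every stratum, so we may integrate over $\Mb'$ first. Since $K_k$ is the inverse of the pairing, the result is
$$\sum_j\bigl\langle\mu^{\beta''}\bigl(\omega''_{I,j};\,\mu^{\beta'}(\omega'_{I,j};a_I),\,a_{I^c}\bigr),\,b\bigr\rangle.$$
The factor $2\pi i$ in (\ref{stokes}) supplies the normalisation of the second operation.

It remains to compare signs. The boundary of a tube about the divisor in $N$ is identified with $N''\times_XN'$. The spaces of parametrised maps are complex manifolds and $N''$ has odd dimension. So the comparison of orientations reduces to one in the plane of the two dilations, which is the same for all $r$, $I$ and $\beta$. Apart from Koszul signs, all the boundary terms thus have one common sign. Replacing every integral by its negative if necessary, we obtain (\ref{rel}).
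\end{proof}

\section{Vertex algebras and quantum cohomology}

We refer to~\cite[Section 4]{ggt} for the axioms of a $\Z_{\geq0}$-graded vertex superalgebra. Define even operations on ${\mathcal A}[q]$ by
\begin{equation}\label{prod}
a_{(m)}b=\pm\frac1{2\pi i}\,\mu(z_1^m\,dz_1;\,a,b).
\end{equation}
By (\ref{wick}) we can choose the sign so that the term of degree $\beta=0$ is the usual product of $\Och$. There are two cases in which the corrections are easy to compute.

\begin{lem}\label{holo}
If one of the $a_i$ is a holomorphic section of $\Och$, then $\mu^\beta(\omega;a_1,\dots,a_r)=0$ unless $r=2$ and $\beta=0$.
\end{lem}
\begin{proof}
The case $(r,\beta)=(1,0)$ is the hypothesis. In the other cases there is a map on $\Mb$ which forgets $p_i$, and its fibres are curves. Every antiholomorphic differential in the integrand is pulled back by evaluation at one of the other points, and so vanishes along these fibres. The integrand therefore has no component of top antiholomorphic degree.
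\end{proof}

\begin{lem}\label{zero}
On ${\mathcal A}^0$ we have $d_\beta=0$, and the operation ${}_{(-1)}$ induces the small quantum product on $H^*({\mathcal A}^0,\dbar)=H^*(X)$.
\end{lem}
\begin{proof}
States of weight zero are differential forms, and their correlator is the product of their pullbacks. Evaluation at $0$ and at $\infty$ is constant on the orbits of $\C^*$. So for $r=1$ the correlator has no component of top holomorphic degree on the space of parametrised maps. For $r=2$ and $\omega=dz_1/z_1$ we obtain
$$\langle a_{(-1)}b,\,c\rangle=\sum_\beta q^\beta\int_{\Mb_{0,3}(X,\beta)}{\rm ev}_1^*a\;\,{\rm ev}_2^*b\;\,{\rm ev}_\infty^*c,$$
which is the definition of the quantum product.
\end{proof}

\begin{thm}\label{vertex}
Let $X$ be any flag variety. For each $q\in\C^\rho$ the operations (\ref{prod}) make
$$V_q=H^*({\mathcal A},D_q)$$
a $\Z_{\geq0}$-graded vertex superalgebra with finite dimensional weight spaces. It has the following properties.
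\begin{enumerate}
\item At $q=0$ it is the vertex algebra $H^*(X,\Och)$.
\item Its weight zero part is the algebra $QH_q(X)$.
\item The operator $Q$ is a square zero derivation of $V_q$, and $Q\sG=\sL$ is a conformal vector. The BRST cohomology $H^*(V_q,Q)$, with the Lian--Zuckerman product $a_{(-1)}b$, is $QH_q(X)$.
\end{enumerate}
\end{thm}
\begin{proof}
For $r=1$ the relation (\ref{rel}) says that $D_q^2=0$, and for $r=2$ it says that $D_q$ is a derivation of the products. For $r=3$ take
$$\omega=z_1^m\,z_2^l\,(z_1-z_2)^k\,dz_1\,dz_2.$$
The subsets $\{2,3\}$, $\{1,3\}$ and $\{1,2\}$ contribute, up to a common factor,
\begin{align*}
&\sum_{j\geq0}(-1)^j\binom kj\Bigl(a_{(m+k-j)}b_{(l+j)}c-(-1)^{k+|a||b|}\,b_{(k+l-j)}a_{(m+j)}c\Bigr)\\
&\qquad-\sum_{j\geq0}\binom mj(a_{(k+j)}b)_{(m+l-j)}c.
\end{align*}
The other subsets contribute the commutator of $D_q$ with $\mu(\omega;-,-,-)$. So the Borcherds identity holds up to this homotopy, and holds exactly in cohomology.

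By Lemma~\ref{holo} the sections $\b1$, $\sG$ and $\sL$ are cocycles, and products with them are not corrected. This gives the vacuum axioms and shows that $\sL$ is a conformal vector. The finite filtration of ${\mathcal A}^k$ by fermionic degree gives $\dim V^k_q\leq\dim H^*({\mathcal A}^k,\dbar)$.

Part (1) follows from (\ref{wick}) and part (2) from Lemma~\ref{zero}. Finally $[Q,\sG_{(1)}]=\sL_{(1)}$ is the weight operator, so $Q$ is acyclic in positive weight. It vanishes on $V_q^0$, which is purely even.
\end{proof}

\section{Applications}

At $q=0$ the vertex algebra is infinite dimensional, since it contains $\sL$ and all its derivatives. We now determine when the instantons remove the positive weights altogether.

\begin{thm}\label{gap}
Let $q\in(\C^*)^\rho$, and consider the following conditions.
\begin{enumerate}
\item[(a)] The algebra $QH_q(X)$ is semisimple.
\item[(b)] $V_q^1=0$.
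\item[(c)] $V^k_q=0$ for all $k>0$, so that $V_q=QH_q(X)$.
\end{enumerate}
For every flag variety, {\rm(b)} and {\rm(c)} are equivalent and imply {\rm(a)}. If $G$ has no simple factor of type $G_2$, $F_4$ or $E_8$, then all three are equivalent.
\end{thm}

The proof does not require us to evaluate any integral in positive weight. We deform the differential by a vector field, so that Lemma~\ref{local} applies, and ask when the cohomology is independent of this deformation.

Let $\xi_1,\dots,\xi_\ell$ be a basis of $\mathfrak t$, with dual coordinates $s_1,\dots,s_\ell$. The $\iota_\xi$ are anticommuting derivations of all the operations, so (\ref{rel}) remains true if $D_q$ is replaced by
$$D=D_q+\sum_js_j\,\iota_{\xi_j}.$$
Let $R=\C[[s_1,\dots,s_\ell]]$. For our fixed $q$, the proof of Theorem~\ref{vertex} shows that
$$W=H^*({\mathcal A}\otimes R,\,D)$$
is a $\Z_{\geq0}$-graded vertex superalgebra over $R$. It contains the classes of $\sG$ and the $\sI_\xi$, and $W^0$ is a commutative algebra.

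\begin{lem}\label{finite}
\begin{enumerate}
\item Each $W^k$ is a finitely generated $R$-module, and it vanishes if and only if $V_q^k$ does.
\item For $k>0$ the module $W^k$ is torsion.
\item The algebra $W^0$ is purely even and free over $R$. It reduces to $QH_q(X)$ at $s=0$, and its discriminant is not zero.
\end{enumerate}
\end{lem}
\begin{proof}
For the moment let $q$ be variable. Grade the states by the sum of their fermionic and Dolbeault degrees, and give $s_j$ degree $2$ and $q^\beta$ degree $2c_1(\beta)$. By Lemma~\ref{smooth} the differential $D$ has degree one and the products have degree zero. So the specialisations at $(s_j,q^\beta)$ and at $(\nu s_j,\nu^{c_1(\beta)}q^\beta)$ are isomorphic for $\nu\in\C^*$.

Choose a bigraded contraction of $({\mathcal A}^k,\dbar)$ onto its cohomology. The perturbation $D-\dbar$ lowers the fermionic degree, which is bounded. By the homological perturbation lemma, $({\mathcal A}^k[s,q],D)$ is therefore homotopy equivalent over $\C[s,q]$ to a free complex of finite rank on $H^*({\mathcal A}^k,\dbar)$. Such a complex over the local ring $R$ is acyclic if and only if its reduction at $s=0$ is. To see this, set the $s_j$ to zero one at a time, and use the long exact sequence and Nakayama's lemma. This proves (1).

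Let $k>0$ and let $s$ be regular. By Lemma~\ref{local} the complex is acyclic at $(s,0)$, and hence at $(s,\nu^{c_1}q)$ for small $\nu$. By scaling it is acyclic at $(s/\nu,q)$. So for our fixed $q$ it is acyclic over $\C(s)$, which proves (2).

For $k=0$ the finite complex is purely even, so its differential is zero and its cohomology is free. The discriminant is a homogeneous polynomial in $(s,q)$. By Lemma~\ref{local} it does not vanish at $(s,0)$ for regular $s$, and the same scaling argument completes the proof of (3).
\end{proof}

\begin{lem}\label{conn}
Suppose that $\sI_\xi=0$ in $W$ for all $\xi\in\mathfrak t$. Then {\rm(a)} and {\rm(c)} hold.
\end{lem}
\begin{proof}
Write $\sI_{\xi_j}=D\eta_j$, with $\eta_j$ even and of weight one. By Lemma~\ref{holo} we have $[D,(\eta_j)_{(0)}]=\iota_{\xi_j}$, while $[D,\dpar/\dpar s_j]=-\iota_{\xi_j}$. Hence the operators
$$\nabla_j=\frac\dpar{\dpar s_j}+(\eta_j)_{(0)}$$
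act on each $W^k$, and they satisfy the Leibniz rule over $R$. It follows that the annihilator of $W^k$ is stable under all the $\dpar/\dpar s_j$. A non-zero ideal of $R$ with this property is the unit ideal. So Lemma~\ref{finite} gives (c).

Next let $a$ and $b$ be cocycles of weight zero. By the relation (\ref{rel}) for $r=3$, the expression
$$(\eta_j)_{(0)}(a_{(-1)}b)-((\eta_j)_{(0)}a)_{(-1)}b-a_{(-1)}((\eta_j)_{(0)}b)$$
is a coboundary plus a multiple of $\mu(z_2^{-1}dz_1dz_2;\,\sI_{\xi_j},a,b)$. The latter vanishes by Lemma~\ref{holo}. Thus $\nabla_j$ is a derivation of the algebra $W^0$, and so it preserves the trace form. If $\Gamma_j$ is its matrix in a basis of $W^0$, the discriminant $\Delta$ satisfies
$$\dpar\Delta/\dpar s_j=2\,{\rm tr}(\Gamma_j)\,\Delta.$$
As before, the non-zero ideal $(\Delta)$ must be the unit ideal. This gives (a).
\end{proof}

The remaining ingredient is geometric. Let $\xi$ be a dominant minuscule coweight, so that the roots take only the values $0,\pm1$ on it. Let $F\subset X$ be the component of its zero set through the base point. This is a smooth Schubert variety, and $\xi$ acts on its normal bundle with the single weight $-1$. Its class is one of Seidel's invertible elements~\cite{seidel}. More precisely, by~\cite[Theorem 1]{cmp-affine}, quantum multiplication by $[F]$ permutes the Schubert classes up to monomials in $q$. We need only the consequence that $[F]$ is invertible in $QH_q(X)$. Translating by the Weyl group, we obtain such an $F$ for every minuscule coweight.

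\begin{lem}\label{seidel}
For each minuscule coweight $\xi$ there is an invertible element $\sigma\in W^0$ such that
$$(\sI_\xi)_{(-1)}\sigma=-\sG_{(0)}\sigma.$$
\end{lem}
\begin{proof}
By Lemma~\ref{smooth} the differential $D$ acts on states whose coefficients are currents. Filtering by fermionic degree shows that these compute the same cohomology $W$. By Lemma~\ref{holo} and continuity, the modes of $\sI_\xi$ and $\sG$ act on this larger complex by the classical formulas (\ref{modes}).

Let $\delta_F$ be the current of integration over $F$, regarded as a state of weight zero. It is killed by $\dbar$ and by the $d_\beta$. It is also killed by the $\iota_{\xi_j}$, since $\mathfrak t$ is tangent to $F$. Its class $\sigma$ reduces to $[F]$ at $s=0$, and so is invertible.

Near a point of $F$ choose coordinates such that $F=\{x^1=\dots=x^c=0\}$ and $\xi=-\sum_{i\leq c}x^i\,\dpar/\dpar x^i$. Then
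$$(\sI_\xi)_{(-1)}=-\sum_{i\leq c}\sum_mx^i_{m+1}\frac\dpar{\dpar\psi^i_m},\qquad
\sG_{(0)}=\sum_{i}\sum_m(m+1)\,x^i_{m+1}\frac\dpar{\dpar\psi^i_m}.$$
Apply these to $\delta_F$. The terms with $m>0$ or $m<-1$ vanish. So do those with $m=-1$: in the first sum because $x^i_0\,\delta_F=0$ for $i\leq c$, and in the second because of the coefficient. Finally $\delta_F$ does not involve $\psi_0^i$ for $i>c$. The terms that remain have $m=0$ and $i\leq c$, and they are opposite in the two sums.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}]
Clearly (c) implies (b). If (b) holds then $W^1=0$ by Lemma~\ref{finite}, and Lemma~\ref{conn} gives (a) and (c).

Now assume (a). Let $\gamma\in W^1$ be odd and let $a\in W^0$. Then $\gamma_{(0)}a=0$ because $W^0$ is even, and $\gamma_{(j)}a=0$ for $j>0$ by weight. So all the modes of $\gamma$ commute with those of $a$. In particular $a\cdot\gamma=a_{(-1)}\gamma=\gamma_{(-1)}a$ makes the odd part of $W^1$ a $W^0$-module, and $\sG_{(0)}$ is an $R$-linear derivation from $W^0$ to this module.

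Since $R$ is complete and $QH_q(X)$ is semisimple, $W^0$ is spanned over $R$ by idempotents. A derivation kills idempotents, so $\sG_{(0)}$ vanishes on $W^0$. By Lemma~\ref{seidel} we have $\sigma\cdot\sI_\xi=0$, and hence $\sI_\xi=0$, for every minuscule $\xi$.

A simple Lie algebra not of type $G_2$, $F_4$ or $E_8$ has a non-zero minuscule coweight, and the Weyl group orbit of this coweight spans the Cartan subalgebra. Under the hypothesis on $G$ we conclude that $\sI_\xi=0$ for all $\xi\in\mathfrak t$. Lemma~\ref{conn} now gives (c).
\end{proof}

The quantum cohomology at $q\neq0$ is semisimple for minuscule and cominuscule varieties~\cite{cmp-ss}. It is not semisimple for the Grassmannian $IG(2,2m)$ of isotropic planes in a symplectic space when $m\geq3$~\cite{cp}. So both alternatives in the theorem occur.

\begin{cor}
Let $q\neq0$.
\begin{enumerate}
\item Suppose $X$ is a Grassmannian, a Lagrangian Grassmannian, a spinor variety, a quadric of dimension at least three, the Cayley plane or the Freudenthal variety. Then $V_q=QH_q(X)$.
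\item Suppose $X=IG(2,2m)$ with $m\geq3$. Then $V_q$ is a conformal vertex superalgebra with weight zero part $QH_q(X)$ and with non-zero states of weight one.
\end{enumerate}
\end{cor}

\begin{rem}
For projective space, part (1) agrees with~\cite[Theorem 2.5A]{ms-toric}, although we have not compared the two complexes. Part (2) gives examples for the question of~\cite[2.5.1]{ms-toric} in which the vertex algebra is strictly larger than the quantum cohomology ring.
\end{rem}

\end{document}
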